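# Hamiltonian torsion implies Gromov–Witten uniruledness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed symplectic manifold with a nontrivial Hamiltonian diffeomorphism of finite order has a nonzero genus-zero Gromov–Witten invariant with a point insertion, in a nonzero class. This proves a conjecture of Atallah and Shelukhin, the Gromov–Witten form of Problem 24 of McDuff and Salamon. It extends McDuff's theorem from circle actions to finite cyclic groups. We also bound the area of the class sharply in terms of the Hofer norm.

## 1. Introduction

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. It is *uniruled* if some rational genus-zero Gromov–Witten invariant $\langle \mathrm{pt},a_2,\dots,a_k\rangle_A$ with $A\ne0$ is nonzero. Let $\mathrm{ur}(M)$ be the least area $\omega(A)$ of such a class, or $\infty$ if there is none. The minimum exists by Gromov compactness.

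The Hofer norm $\|g\|$ is the infimum of $\ell(H)=\int_0^1(\max H_t-\min H_t)\,dt$ over Hamiltonians $H$ generating $g$.

Atallah and Shelukhin conjectured that $M$ is uniruled whenever $\mathrm{Ham}(M,\omega)$ has nontrivial torsion [AS, Conjecture 1]; see [MS, Chapter 14, Problem 24]. The previous results are as follows.

- Polterovich [P] excluded torsion when $M$ is symplectically aspherical.
- McDuff [M] proved uniruledness when $M$ has a nontrivial Hamiltonian circle action.
- Atallah and Shelukhin [AS] excluded torsion in the Calabi–Yau and negative monotone cases. For monotone $M$ they showed that torsion deforms a quantum Steenrod power of the point class. When $\omega(\pi_2M)=r\mathbb Z$, they proved $\|g\|\ge r/k$ for $g$ of order $k\geq 2$.
- Bai, Shelukhin, Wilkins and Xu [BSWX, Theorem 1.3] extended the Steenrod statement to all closed $M$. This gives a $J$-holomorphic sphere through every point. They leave open whether any ordinary Gromov–Witten invariant, even one with descendants, must be nonzero [BSWX, Remark 1.4].

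**Theorem.** *If $g\in\mathrm{Ham}(M,\omega)$ has finite order $k\ge2$, then $M$ is uniruled and*
$$\mathrm{ur}(M)\le k\,\|g\|.$$

The inequality is sharp for all $n$ and $k$. On $\mathbb{CP}^n$ with lines of area $1$ we have $\mathrm{ur}=1$, and $\mathrm{diag}(e^{2\pi i/k},1,\dots,1)$ is generated by a Hamiltonian of length $1/k$.

**Corollary.**

1. *If $M$ is not uniruled, then $\mathrm{Ham}(M,\omega')$ is torsion-free for every $\omega'$ deformation equivalent to $\omega$.*
2. *If a nonconstant function $H$ generates a circle action of period one, then $\mathrm{ur}(M)\le\max H-\min H$.*

Part 1 follows from deformation invariance. For part 2, apply the theorem to the time-$1/p$ map for a large prime $p$.

### Method

Mak, Seyfaddini and Smith [MSS] treat orbifold curves as equivariant maps from their covers. Their global Kuranishi charts are built on equivariant projective embeddings, with a centralizer as gauge group. We apply this construction to the orbifold strata of the moduli spaces themselves. The proof has three steps.

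1. The Riemann–Roch integrals over these strata add up to a virtual character (§3). Such counts satisfy congruences, which rational counts do not.
2. If $M$ is not uniruled, the strata of nonconstant curves through a point contribute zero (§4).
3. An element of prime order $p$ gives two Seidel-type series with coefficients in the representation ring of $\mathbb Z/p$. A degeneration computes their product at the identity and at a generator. The two answers are incompatible modulo $p$ (§5).

Step 2 is inspired by Givental and Tonita's Riemann–Roch theorem for algebraic quantum K-theory [GT]. Step 3 uses Seidel's construction [Se] and the inclusion–exclusion of Givental and Lee [G, L]. Applying a $p$-fold power operation to the point class is an idea from [AS, BSWX] and the work cited there. Our operation is an analogue of the quantum Adams operations of Bai and Lee [BL].

## 2. Charts and virtual classes

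A *curve* is a connected nodal curve of genus zero. Cohomology has complex coefficients, and is Čech cohomology on moduli spaces. Chow groups and Borel–Moore homology of quotient stacks are the equivariant ones [EG], also with complex coefficients. We write DM for Deligne–Mumford.

### 2.1. Moduli problems

A *target* is a smooth bundle $X\to Q$ with fibre $M$, where $Q$ is a point or an open subset of $\mathbb P^1\times\mathbb P^1$. It carries an almost complex structure $J$ making the projection holomorphic. It also carries a closed integral form $\eta$ that tames $J$ on a compact region containing all curves considered. Write $V$ for the vertical tangent bundle.

A *weighting* of a family of curves assigns a nonnegative integer to each component of each fibre, additively under smoothing of nodes. A *problem* consists of a smooth algebraic stack $\mathfrak B$ of finite type, a weighted family of marked curves $\mathcal C\to\mathfrak B$, and a morphism $f:\mathcal C\to Q$.

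A *solution* is a point $b\in\mathfrak B$ with a $J$-holomorphic lift $u:C_b\to X$ of $f_b$, whose $\eta$-area on each component equals the weight. We write $Z$ for a compact, open and closed part of the orbispace of solutions. Isotropy groups will always be finite.

In an *equivariant problem* we are also given an automorphism $\gamma$ of the target and a compatible finite-order automorphism $h$ of $\mathcal C$ over $\mathfrak B$. We then require $u\circ h=\gamma\circ u$.

The basic example has $X=M$ and $\mathfrak B=\mathfrak M_{k,d}$. This is the stack of $k$-pointed curves of total weight $d$ whose weight-zero components have at least three special points. It is smooth, and $\mathfrak M_{k+1,d}\to\mathfrak M_{k,d}$ is its universal curve [C]. The solutions are the usual stable maps.

### 2.2. Charts

Fix a Hermitian connection $\nabla$ on $V$, invariant under any given finite symmetry group. Let $D^s_u$, $0\le s\le1$, be the straight line from the linearized Cauchy–Riemann operator $D_u^0$ to the complex-linear operator $D_u^1=(u^*\nabla)^{0,1}$.

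A *chart* for $Z$ is determined by three choices.

**(a)** A list of algebraic vector bundles on $\mathfrak B$ whose space of frames $B$ is a separated DM stack. Thus $\mathfrak B=[B/G_{\mathbb C}]$, where $G$ is a product of unitary groups with Lie algebra $\mathfrak g$.

**(b)** Continuous Hermitian metrics on the pullbacks of these bundles to $Z$. The unitary frames form a compact $\widetilde Z$ with $Z=[\widetilde Z/G]$.

**(c)** A complex $G$-representation $W$ and an equivariant linear map $\lambda$ from $W$ to smooth fibrewise $(0,1)$-forms on $\mathcal C_B\times X$ with values in $V$. The forms vanish near the nodes, and
$$D^s_u+\lambda:\Omega^0(u^*V)\oplus W\longrightarrow\Omega^{0,1}(u^*V)$$
is onto along $\widetilde Z$ for every $s$. In an equivariant problem, all forms and sections are taken invariant.

These choices exist for our moduli stacks. For (a), take a line bundle whose degree on each component is
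$$\deg\omega_{\log}+3(\text{weight}+\text{degree of the given maps to }\mathbb P^1).$$
By stability it is very ample. Once trivialized at a marked point, it is unique up to unique isomorphism. Frames of its space of sections give projective embeddings, so $B$ is a quasi-projective variety. Taking the direct sum over all marked points respects symmetries that permute them.

Choice (b) exists by a partition of unity. Choice (c) exists by unique continuation and equivariant finite-dimensional approximation [AMS2, Lemma 4.2]. The same argument lets us make $\lambda$ vanish near any given invariant closed subset of $\mathcal C$ that is finite over $\mathfrak B$.

The *thickening* $T$ is a small invariant neighbourhood of $\widetilde Z$ in
$$\{(b,u,e): b\in B,\ e\in W,\ u\text{ lifts }f_b,\ \bar\partial_Ju+\lambda(e)=0\}.$$

Besides Gromov compactness, our analytic input is the gluing theorem, in the following form [Sw; AMS1; AMS2].

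> The map $T\to B$ is a relatively smooth manifold: it is locally a product, with smooth fibres varying continuously. Its vertical tangent bundle along $\widetilde Z$ is $\ker(D^0+\lambda)$. More generally, kernels of surjective linear Cauchy–Riemann operators along such a family form vector bundles.

These references treat maps to $X$. Since holomorphic curves in $Q$ are unobstructed, the space of lifts of $f$ is a transverse fibre of the space of maps. As in [MSS], the equivariant case follows by enlarging $W$ and taking the $h$-fixed locus.

The obstruction bundle is $W\oplus i\mathfrak g$. Its section consists of $e$ and the logarithm of the Gram matrix of the frame, extended continuously and equivariantly from $\{e=0\}$. The zero set is $\widetilde Z$.

The path $D^s$ makes the vertical tangent bundle complex. Together with $\mathfrak g\oplus i\mathfrak g=\mathfrak g_{\mathbb C}$, this gives a complex structure on the virtual tangent bundle
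$$T^{\rm vir}=T\mathfrak B+\operatorname{Ind}(u^*V),\qquad T\mathfrak B=TB-\mathfrak g_{\mathbb C},\qquad \operatorname{Ind}(u^*V)=\ker(D^1+\lambda)-W.$$
Capping the fundamental class of $T/G$ with the Thom class defines $[Z]\in H_*(Z):=H^*(Z)^\vee$.

For $\mathfrak M_{k,d}$ this is the genus-zero virtual class of [AMS1, AMS2, HS], which we use to define Gromov–Witten invariants. Note that (c) requires surjectivity with the domain fixed. Charts can therefore be pulled back along maps of bases.

**Lemma 1.**

1. *The class $[Z]$ does not depend on the chart.*
2. *Let $X=M$, and let $c:\mathcal C\to\mathcal C'$ be a contraction of weight-zero subtrees. Alternatively, in an equivariant problem with $\gamma$ acting trivially on $M$, let $c$ be the quotient by $h$. If the weights on $\mathcal C$ are pulled back from $\mathcal C'$, the two problems have the same solutions and virtual class.*
3. *Suppose two families are glued at marked points lying over the same constant point of $Q$. In the equivariant case, suppose that $h$ fixes these points and that $\gamma$ acts trivially on that fibre $M$. Then $[Z_1\times_MZ_2]$ pushes forward to $([Z_1]\times[Z_2])\cap(\mathrm{ev}\times\mathrm{ev})^*[\Delta_M]$.*
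4. *Let $\mathfrak B'\to\mathfrak B$ be proper and of DM type, with $\mathfrak B'$ possibly singular, and put $Z'=Z\times_{\mathfrak B}\mathfrak B'$. There is a map $\mathrm{vir}^!:CH_*(\mathfrak B')\to H_*(Z')$ commuting with proper pushforward. If $\mathfrak B'$ is smooth, then $\mathrm{vir}^![\mathfrak B']=[Z']$.*

*Proof.* (1) We use the double framing of [AMS2, MSS]. Given two charts, take both lists of bundles and the representation $W\oplus W'$. In this third chart, $e'=0$ is transverse along the fibres. It cuts out a neighbourhood of the zero set in the principal $G'_{\mathbb C}$-bundle of primed frames over $T$.

Extend the primed metrics over $T/G$. The primed Gram equation then cuts out, transversally, a principal $G'$-bundle over $T$. So the first and third charts give the same class, and by symmetry so does the second. Different extensions of the section from $\{e=0\}$ are joined by a linear homotopy with constant zero set.

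(2) Choose a chart for $\mathcal C'$ with $\lambda$ vanishing near the image of the locus where $c$ is not a local isomorphism. This image is finite over the base. Pull $\lambda$ back to $\mathcal C$.

A perturbed solution is holomorphic near this locus. It is therefore constant on contracted subtrees, and it descends across branch points by removal of singularities. The thickenings are thus identified, as are the kernels of the operators $D^s+\lambda$. The indices agree because $H^*(C,c^*\mathcal E)^h=H^*(C',\mathcal E)$ for holomorphic bundles $\mathcal E$. So the pulled-back data are a chart, with the same orientation.

(3) Choose charts whose perturbations vanish near the marked points, and for which evaluation is onto on each $\ker(D^s+\lambda)$. Then $T_1\times_MT_2$ is cut out transversally and is a thickening for the glued problem.

(4) The pullback of $T\to B$ is a topological submersion with oriented fibres. Pull the equivariant Borel–Moore class of a cycle back along it, and cap with the Thom class. Both operations commute with proper pushforward. For smooth $\mathfrak B'$, the pulled-back data are a chart. ∎

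## 3. A character-valued count

Let a finite cyclic group $\Gamma$ act on a problem, possibly permuting marked points, and preserving $Z$. For $\gamma\in\Gamma$, let $\mathfrak B^\gamma$ be the stack of pairs $(b,h)$, where $h$ is a finite-order automorphism of $C_b$ identifying $b$ with $\gamma b$. Let $Z^\gamma$ consist of the solutions of this equivariant problem that lie over $Z$. For $\gamma=1$, this is the inertia orbispace of $Z$.

A bundle restricted to $Z^\gamma$ splits into eigenbundles of $h$. On a line with eigenvalue $\xi$ and first Chern class $x$, set
$$\mathrm{ch}_h=\xi e^x,\qquad \mathrm{Td}_h=\begin{cases}x/(1-e^{-x}),&\xi=1,\\ 1/(1-\xi^{-1}e^{-x}),&\xi\ne1.\end{cases}$$
Extend $\mathrm{ch}_h$ additively and $\mathrm{Td}_h$ multiplicatively.

We use the equivariant orbifold index theorem [K, V].

> Let $Y$ be an almost complex orbifold presented by a locally free action of a compact group, with a commuting $\Gamma$-action. A compactly supported class $\beta\in K_\Gamma(Y)$ has a Dolbeault index in $R(\Gamma)$. Its trace at $\gamma$ is $\int_{Y^\gamma}\mathrm{ch}_h(\beta)\,\mathrm{Td}_h(TY)$, where $Y^\gamma$ is the orbifold of points $y$ with an isomorphism $y\cong\gamma y$.

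The compactly supported case reduces to the closed case by excision.

**Proposition 2.** *For $\alpha\in K_\Gamma(Z)$, the function*
$$\gamma\longmapsto\chi_\gamma(Z,\alpha):=\int_{[Z^\gamma]}\mathrm{ch}_h(\alpha)\,\mathrm{Td}_h(T^{\rm vir})\tag{1}$$
*is a virtual character of $\Gamma$.*

*Proof.* Choose a $\Gamma$-equivariant chart with $B$ a manifold. After shrinking $T$, embed it fibrewise and equivariantly in $B\times R$, where $R$ is a complex representation of $G\times\Gamma$. After enlarging $R$, the normal bundle $N$ is complex and $N\oplus T^{\rm vert}T\cong R$. A fibrewise tubular neighbourhood $U$ is open in $B\times R$, so it is a smooth manifold.

Put
$$Y=(U\times\mathfrak g)/G,\qquad \mathcal O b=W\oplus N\oplus(i\mathfrak g\oplus\mathfrak g).$$
Extend the obstruction section by the tautological sections of $N$ and $\mathfrak g$. Its zero set is still $Z$.

Identifying the added $\mathfrak g$ with the orbit directions gives $TY\cong TB\oplus R$. So $Y$ is almost complex. We choose the sign of this identification so that $TY-\mathcal Ob=T^{\rm vir}$ as stably complex bundles.

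The section defines a compactly supported Koszul class $\kappa\in K_\Gamma(Y)$. Extend $\alpha$ to a neighbourhood of $Z$. We claim that (1) is the character of the index of $\kappa\alpha$.

We have
$$Y^\gamma=\coprod_{(\nu)}(U\times\mathfrak g)^{(\nu,\gamma)}/Z_G(\nu),$$
where $\nu$ runs over conjugacy classes of finite order in $G$. The smooth stacks $[B^{(\nu,\gamma)}/Z_{G_{\mathbb C}}(\nu)]$ form an open and closed decomposition of $\mathfrak B^\gamma$.

The fixed thickening $T^{(\nu,\gamma)}$ consists of equivariant perturbed solutions, and surjectivity passes to invariant parts. With the invariant part of the obstruction bundle, it is therefore a chart for the corresponding part of $Z^\gamma$. This is the chart of [MSS], now allowing unbalanced nodes.

The corresponding part of $Y^\gamma$ is a stabilization of this chart. The class $\mathrm{ch}_h(\kappa)$ is the Thom class of the invariant part of $\mathcal Ob$ times $\mathrm{Td}_h(\mathcal Ob)^{-1}$. The index theorem now gives (1). ∎

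**Remark 3.** The projection $U\to B$ is a smooth submersion. So $Y$ restricts to a model of the same kind over any smooth closed invariant substack $\mathfrak D\subset\mathfrak B$. By functoriality of the index, $\kappa\,\alpha\,[\mathcal O_{\mathfrak D}]$ has index $\chi(Z|_{\mathfrak D},\alpha)$.

## 4. The vanishing theorem

In this section $X=M$ and $J$ is $\omega$-compatible. We fix $L<\mathrm{ur}(M)$. A subscript $A$ on an integral restricts it to maps in the class $A$.

**Lemma 4.** *Let $0<\omega(A)\le L$. For all $\theta\in CH_*(\mathfrak M_{k,d})$ and $a_i\in H^*(M)$,*
$$\int_{\mathrm{vir}^!\theta,\,A}\mathrm{ev}_1^*\mathrm{pt}\cdot\prod_{i\ge2}\mathrm{ev}_i^*a_i=0.$$

*Proof.* Consider a boundary stratum $\prod_v\mathfrak M_{k_v,d_v}$ and a splitting $A=\sum A_v$. Among vertices with $A_v\ne0$, choose one nearest to the first marked point. The map is constant along the path to this vertex, so $\mathrm{ev}_1$ equals evaluation at one of its special points. Lemma 1(3) then gives the following.

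> $(*)$ The integral of a monomial in $\psi$-classes over a boundary stratum, with the given insertions, is a sum of products. Each product has a factor that is a descendant invariant with a point insertion, in a class of area in $(0,L]$. The $\psi$-degree of this factor is at most that of the monomial.

We first show that all such descendant invariants vanish, as in [HLR]. We induct on the $\psi$-degree, for all classes at once. Degree zero is the hypothesis $L<\mathrm{ur}(M)$.

If $k\ge3$, then $\psi_i$ is the sum of the boundary divisors separating $i$ from two other fixed markings. So $(*)$ lowers the degree. If $k\le2$, the divisor equation [H] expresses $\omega(A)$ times the invariant through the invariant with an extra insertion $[\omega]$ and terms of lower degree. The point insertion is retained in every nonzero term. This reduces to $k\ge3$.

It remains to show that $CH_*(\mathfrak M_{k,d})$ is spanned by $\psi$-monomials pushed forward from strata; compare [BS]. Each locally closed stratum is a finite quotient of a product of stacks of smooth pointed rational curves. The factors are open subsets of affine spaces, $B\mathbb G_m$, or $B(\mathbb G_a\rtimes\mathbb G_m)$. The Chow group of such a product is spanned by $\psi$-monomials. The localization sequence gives the spanning statement, and $(*)$ finishes the proof. ∎

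Now let $\mathfrak F$ be a smooth quotient stack. Let $\pi:\bar{\mathcal C}\to\mathfrak F$ be a family of curves of total weight $d>0$, with a marked point $y$. Contracting unstable weight-zero components gives a morphism $\mathfrak F\to\mathfrak M_{1,d}$. Let $Z_{\mathfrak F}$ be the space of solutions.

Since $\mathfrak F$ is smooth, a class $\tau\in CH_*(\bar{\mathcal C})$ defines a topological bivariant class for $\pi$ [FM]. It can be pulled back along the continuous map $Z_{\mathfrak F}\to\mathfrak F$ and used for integration along the fibres. We obtain classes
$$\pi_*(\mathrm{ev}^*a\cdot\tau)\in H^*(Z_{\mathfrak F}),\qquad a\in H^*(M).$$
Call the algebra they generate *tautological*. Taking $\tau$ supported on a section shows that it contains evaluation classes at sections and algebraic classes from $\mathfrak F$.

**Lemma 5.** *Suppose that $\mathfrak F\to\mathfrak M_{1,d}$ is proper and of DM type. For every tautological $\beta$ and every $A$ with $0<\omega(A)\le L$,*
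$$\int_{[Z_{\mathfrak F}],\,A}\mathrm{ev}_y^*\mathrm{pt}\cdot\beta=0.$$

*Proof.* By Lemma 1(2) and (4), $[Z_{\mathfrak F}]=\mathrm{vir}^![\mathfrak F]$, computed with a chart on $\mathfrak M_{1,d}$.

Take $\beta=\prod_{j=1}^r\pi_*(\mathrm{ev}^*a_j\cdot\tau_j)$. Let $\theta\in CH_*(\bar{\mathcal C}^r)$ be the refined product of the $\tau_j$ on the fibre power over the smooth stack $\mathfrak F$. The map $\mathrm{vir}^!$ is given by bivariant classes, so it commutes with the fibre integrations. The integral therefore equals
$$\int_{\mathrm{vir}^!\theta,\,A}\mathrm{ev}_y^*\mathrm{pt}\cdot\prod_j\mathrm{ev}_j^*a_j.$$

Let $\mathcal U$ be the universal curve over $\mathfrak M_{1,d}$. The contraction $\bar{\mathcal C}^r\to\mathcal U^r$ is proper, of DM type, and compatible with evaluation. Push $\theta$ forward along it.

The morphism $\mathfrak M_{1+r,d}\to\mathcal U^r$ is proper, representable and surjective, so it is surjective on Chow groups. Lift the pushed-forward class to $\mathfrak M_{1+r,d}$. By Lemma 1(2) and (4), the integral becomes one of those in Lemma 4. ∎

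Fix $m\ge1$. Let $\mathfrak G_d$ be the stack of curves of total weight $d$ with marked points $y_0,\dots,y_{m-1},y_+,y_-$ and a degree-one map $z:C\to\mathbb P^1$ satisfying
$$z(y_j)=e^{2\pi ij/m},\qquad z(y_+)=0,\qquad z(y_-)=\infty.$$
Every weight-zero component contracted by $z$ must have at least three special points. The group $\mu_m$ acts by rotating $z$ and relabelling the $y_j$. It acts trivially on $M$.

**Proposition 6.** *Let $\mathfrak B_0\subset\mathfrak G_d$ be a smooth closed invariant substack. Let $Z_0$ be its space of solutions of $\omega$-area $\varepsilon$, where $0<\varepsilon\le L$. For all $\gamma\in\mu_m$ and $a,a'\in H^*(M)$,*
$$\int_{[Z_0^\gamma]}\mathrm{Td}_h(T^{\rm vir})\cdot\mathrm{ev}_{y_0}^*\mathrm{pt}\cdot\mathrm{ev}_{y_+}^*a\cdot\mathrm{ev}_{y_-}^*a'=0.$$

*Proof.* We work over one connected component of $\mathfrak B_0^\gamma$.

*Step 1: passing to the quotient.* Let $c:\mathcal C\to\bar{\mathcal C}=\mathcal C/\langle h\rangle$ be the quotient map. In characteristic zero the quotient is flat and commutes with base change. Its fibres are nodal curves of genus zero, and the image $y$ of $y_0$ is a smooth point.

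There is a unique rational weighting of $\bar{\mathcal C}$ that pulls back, as a multidegree, to the given weighting. Its total $\bar d>0$ is constant. Let $\mathfrak F$ be the open substack where this weighting is integral. Every equivariant solution lies over $\mathfrak F$.

By Lemma 1(2), the equivariant problem has the same solutions and virtual class as the problem of maps $\bar u:\bar C\to M$ over $\mathfrak F$.

*Step 2: $\mathfrak F\to\mathfrak M_{1,\bar d}$ is proper and of DM type.* The morphism
$$\overline M_{0,1}(\mathbb P^1,\bar d)\to\mathfrak M_{1,\bar d}$$
is surjective. It is smooth because genus-zero maps to $\mathbb P^1$ are unobstructed. So we may check the claim after this base change.

The fibre product parametrizes points $(b,h)$ of our component together with an $h$-invariant map $C_b\to\mathbb P^1$ whose multidegree is the weighting. Integrality is then automatic. Without $h$, these data form a closed substack $\mathfrak K$ of
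$$\overline M_{0,m+2}\big(\mathbb P^1\times\mathbb P^1,(1,d)\big).$$
The fibre product is thus open and closed in the twisted inertia stack $\mathfrak K^\gamma$. This is finite over the proper DM stack $\mathfrak K$, which proves the claim.

*Step 3: the index has tautological Chern characters.* Fix a class $\bar A$, and restrict $Z_{\mathfrak F}$ to the compact part where $[\bar u]=\bar A$. Decompose $c_*\mathcal O=\bigoplus_\xi\mathcal L_\xi$ into eigensheaves, which are flat over $\mathfrak F$. Give $\mathcal E=\bar u^*TM$ the holomorphic structure defined by $\nabla$.

By the projection formula, the eigenparts of $\operatorname{Ind}(u^*TM)$ are $\operatorname{Ind}(\mathcal E\otimes\mathcal L_\xi)$. We claim that
$$\mathrm{ch}\operatorname{Ind}(\mathcal E\otimes\mathcal L_\xi)=\pi_*\big(\mathrm{ev}^*\mathrm{ch}(TM)\cdot\tau_\xi\big),\tag{2}$$
where $\tau_\xi$ is the Baum–Fulton–MacPherson class of $\mathcal L_\xi$ divided by $\mathrm{td}(T\mathfrak F)$.

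For an algebraic vector bundle in place of $\mathcal E$, this is the Riemann–Roch theorem [F, Theorem 18.3; EG]. We reduce to that case.

By compactness, there is a relatively very ample $\mathcal O(1)$ on $\bar{\mathcal C}$ such that $\mathcal E(1)$ is globally generated on every fibre. In genus zero this implies that $H^1$ vanishes, both on $\bar C$ and after pullback to $C$. By linear gluing, the spaces $H^0(\mathcal E(1))$ form a vector bundle.

Evaluation of sections maps each $\bar C$ holomorphically to a Grassmannian. This defines a continuous map $Z_{\mathfrak F}\to\mathfrak Q$, where $\mathfrak Q$ is the algebraic stack of maps from fibres of $\bar{\mathcal C}$ to that Grassmannian, modulo the general linear group. The stack $\mathfrak Q$ is smooth over $\mathfrak F$, and $\mathcal E$ is the pullback of an algebraic bundle on its family of curves.

The equivariant index is pulled back from $\mathfrak Q$ as well. Indeed, tensor the Euler sequence of the projective embedding with $\mathcal E$, and pull it back to $C$. This resolves $c^*\mathcal E$ by two globally generated bundles, and the index is the difference of their bundles of sections. Pulling back Riemann–Roch from $\mathfrak Q$ proves (2).

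*Step 4: conclusion.* A tautological class of degree zero is a locally constant function with finitely many values. Any function of it is therefore a polynomial in it, and is tautological.

The eigenparts of $T\mathfrak B_0$ are algebraic. Together with (2), this shows that $\mathrm{Td}_h(T^{\rm vir})$ is tautological. The area of $u=\bar u\circ c$ is the tautological function $\pi_*(\mathrm{ev}^*[\omega]\cdot c_*[\mathcal C])$. So the indicator function of the locus where this area equals $\varepsilon$ is also tautological.

On that locus, $0<\omega(\bar A)\le\varepsilon\le L$. Apply Lemma 5 to each such $\bar A$, and sum. ∎

## 5. Proof of the theorem

Let $p$ be a prime dividing $k$. Then $g^{k/p}$ has order $p$ and norm at most $(k/p)\|g\|$. So we may assume that $k=p$.

Let $H$ generate $g$, with flow $\phi^t$ and convention $\iota_{X_H}\omega=-dH$. After reparametrizing time, we may take $H$ to be $1$-periodic. Put $L=p\,\ell(H)$ and $\zeta=e^{2\pi i/p}$. We assume $L<\mathrm{ur}(M)$ and derive a contradiction.

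### 5.1. An equivariant fibration

Write $v=re^{2\pi i\vartheta/p}\in\mathbb C$, with $\vartheta\in\mathbb R/p\mathbb Z$. Let $\beta(r)$ be smooth and nondecreasing, equal to $0$ for $r\le1/2$ and to $1$ for $r\ge1$. On $\mathbb C\times M$ put
$$\Omega=\omega-d\big(\beta(r)H_\vartheta\,d\vartheta\big).$$
This form is invariant under $(v,x)\mapsto(\zeta v,x)$.

Since $\phi^{\vartheta+1}=\phi^\vartheta g$ and $g^p=1$, the map $(v,x)\mapsto(v,\phi^\vartheta x)$ is well defined for $r\ge1$. It pulls $\Omega$ back to $\omega$. Using it as a clutching map gives a bundle $P\to\mathbb P^1$ with a $\mu_p$-action and an invariant closed form $\Omega$.

The action is trivial on the fibre over $0$. In the trivialization over $|v|\ge1$, we have $\Omega=\omega$, and $\zeta$ acts by
$$(v,x)\mapsto(\zeta v,g^{-1}x).$$
Choose an invariant compatible complex structure on the vertical bundle, constant in this trivialization.

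Let $Q=\mathbb P^1\times\mathbb P^1\smallsetminus\{(\infty,\infty)\}$, with coordinates $(z_+,z_-)$ and action $(z_+,z_-)\mapsto(\zeta^{-1}z_+,\zeta z_-)$. The map
$$\rho:Q\to\mathbb P^1,\qquad \rho=\bar z_++z_-,$$
is smooth and equivariant. Put $X=\rho^*P$, with the pulled-back form $\Omega$.

Define $J$ on $X$ by the pulled-back vertical structure and the $\Omega$-horizontal lift of the complex structure of $Q$. Over the compact set $\{\min|z_\pm|\le3\}$, the sum of $\Omega$ and a large multiple of the Fubini–Study forms tames $J$. An invariant rational perturbation of this form, rescaled, gives $\eta$. Thus $X$ is a target.

### 5.2. Two series

Let $\mathfrak B_+$ parametrize weighted curves with a marked point $y_+$ and a degree-one map $z_+:C\to\mathbb P^1$ satisfying $z_+(y_+)=0$. Contracted components of weight zero must have at least three special points. Put $f=(z_+,0)$. Define $\mathfrak B_-$ in the same way, with $f=(0,z_-)$.

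Let $Z_\pm(E)$ be the space of solutions with $\int u^*\Omega=E$. Here and below we take the union over all total weights. By Gromov compactness, only finitely many homology classes occur below any bound on $E$.

The vertical part of $u^*\Omega$ is nonnegative. The horizontal part of $\Omega$ on $P$ is $-\beta'H\,dr\wedge d\vartheta$. The map $\rho$ is an orientation-reversing diffeomorphism on the $z_+$-axis and an orientation-preserving one on the $z_-$-axis. Hence solutions satisfy
$$E_+\ge p\int_0^1\min H_t\,dt,\qquad E_-\ge-p\int_0^1\max H_t\,dt,$$
and so
$$E_++E_-\ge-L.\tag{3}$$

The marked points evaluate into the fibre $M$ over $(0,0)$, on which $\mu_p$ acts trivially. Let $[x]\in K(M)$ be the class of a point, so that $\mathrm{ch}[x]=\mathrm{pt}$. For $\gamma\in\mu_p$, define the Novikov series
$$S_\pm(\gamma)=\sum_E\chi_\gamma\big(Z_\pm(E),\mathrm{ev}^*[x]\big)\,q^E.$$
By Proposition 2, each coefficient is a virtual character of $\mu_p$. Write $O(q^{>0})$ for a series with only positive exponents.

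**Proposition 7.** *Under the assumption $L<\mathrm{ur}(M)$,*
$$S_+(1)S_-(1)=1+O(q^{>0}),\qquad S_+(\zeta)S_-(\zeta)=O(q^{>0}).$$

### 5.3. Proof of Proposition 7

We treat both identities at once. Let $(m,\gamma)$ be $(1,1)$ or $(p,\zeta)$, and work $\mu_m$-equivariantly.

**The base.** For $t=(t_+,t_-)\in\mathbb C^2$, let $\Sigma_t\subset(\mathbb P^1)^3$ be given by the homogenized equations
$$z\,z_+=t_+,\qquad z^{-1}z_-=t_-.$$
If $t_+t_-\ne0$, this is a line with coordinate $z$. The fibre $\Sigma_0$ is a chain of three lines, with coordinates $z_+$, $z$ and $z_-$. The generator $\zeta$ acts by $(z,z_+,z_-)\mapsto(\zeta z,\zeta^{-1}z_+,\zeta z_-)$.

Let $\mathfrak B$ parametrize:

- a point $t\in\mathbb C^2$;
- a weighted curve $C$ with marked points $y_0,\dots,y_{m-1}$;
- a map $F:C\to\Sigma_t$ of degree one over each component, with $z(F(y_j))=\gamma^j$.

We impose the same stability condition as before, and put $f=(z_+,z_-)\circ F$.

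To describe $\mathfrak B$ locally, add sections that make $\Sigma_t$ a stable $N$-pointed curve. Choose them away from the images of contracted components. They lift uniquely to $C$, and $F$ becomes the stabilization map.

Thus $\mathfrak B$ is étale locally the pullback of the stack of prestable $N$-pointed curves along a map $\mathbb C^2\to\overline M_{0,N}$ transverse to the boundary. It follows that $\mathfrak B$ is smooth, and that the smoothing parameters of the nodes of $C$ are part of a coordinate system. Up to a unit, $t_\pm$ is the product of the parameters of the nodes on the path from the $z$-component to the $z_\pm$-component.

Let $D^\pm_e$ be the locus where such a node has total weight $e$ on its $z_\pm$ side. By stability, different nodes on the path give different values of $e$. So the $D_e^\pm$ are smooth invariant divisors meeting transversally, and
$$\operatorname{div}(t_\pm)=\sum_eD_e^\pm.$$

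**The point constraints.** Let $X_j\to\mathbb C^2$ be the bundle whose fibre at $t$ is the fibre of $X$ over $f(y_j)$. Choose a smooth section $x_0$ of $X_0$, and put $x_j=\gamma^jx_0$.

On $\Sigma_{(1,1)}$ we have $|\rho|=|z|+|z|^{-1}\ge2$. So $X$ is the product there, with $\Omega=\omega$. Choose $x_0$ so that $x=x_0(1,1)$ is *not fixed by $g$*. This is the only place where we use $g\ne1$.

Let $\alpha$ be the pullback, under evaluation, of the equivariant K-theory Thom class of the section $(x_0,\dots,x_{m-1})$ of $X_0\times_{\mathbb C^2}\dots\times_{\mathbb C^2}X_{m-1}$.

**A constant index.** Fix $E\le0$. The solutions of $\Omega$-area $E$ with $|t_\pm|\le2$ form a compact set. Build the model $(Y,\kappa)$ of §3 near this set, and restrict it to the open polydisc $|t_\pm|<2$. The support of $\kappa$ is proper over the polydisc.

For $t'$ in the polydisc, let $I(t')$ be the trace at $\gamma$ of the index of
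$$\kappa\cdot\alpha\cdot\mathrm{Kos}(t_+-t'_+)\cdot\mathrm{Kos}(t_--t'_-),$$
where $\mathrm{Kos}$ denotes the Koszul class of a function. These compactly supported classes are homotopic, so $I(t')$ is constant.

**The value at $(1,1)$.** The map $t$ is a submersion there, so Remark 3 applies to its fibre. The solutions are stable holomorphic maps to $M$ with a parametrized component, and $E$ is their area. For $E<0$ there are none. For $E=0$ they are the constant maps, which are regular and form a copy of $M$.

For $m=1$, the count for $E=0$ is $\chi(M,[x])=1$. For $m=p$, the constraint $(x,g^{-1}x,\dots,g^{1-p}x)$ is not on the diagonal, so $\alpha$ vanishes on the constant maps. Hence
$$I(1,1)=\begin{cases}1,&m=1\text{ and }E=0,\\0,&\text{otherwise.}\end{cases}\tag{4}$$

**The value at $(0,0)$.** In equivariant K-theory with supports, inclusion–exclusion gives
$$\mathrm{Kos}(t_+)\,\mathrm{Kos}(t_-)=\sum_{I_+,I_-\ne\emptyset}(-1)^{|I_+|+|I_-|}\,[\mathcal O_{\mathfrak D(I_+,I_-)}],$$
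where
$$\mathfrak D(I_+,I_-)=\bigcap_{e\in I_+}D_e^+\cap\bigcap_{e\in I_-}D_e^-.$$
By Remark 3, $I(0,0)$ is the corresponding alternating sum of the numbers $\chi_\gamma(Z|_{\mathfrak D},\alpha)$.

Fix a stratum $\mathfrak D$, and cut its curves at the nodes labelled $\min I_+$ and $\min I_-$. This gives
$$\mathfrak D=\mathfrak B_+\times\mathfrak B_0\times\mathfrak B_-.$$
The outer factors have total weights $\min I_\pm$. The middle factor is a smooth closed invariant substack of some $\mathfrak G_{d_0}$.

On the middle curve $f=(0,0)$. So the middle curve maps to the fibre $M$ on which the group acts trivially. The space of solutions is the union of the spaces
$$Z_+(E_+)\times_MZ_0(\varepsilon)\times_MZ_-(E_-),\qquad E_++\varepsilon+E_-=E,$$
where $\varepsilon$ is the area of the middle curve. The same description holds for the twisted inertia spaces. The normalization sequence gives
$$T^{\rm vir}=T_+^{\rm vir}+T_0^{\rm vir}+T_-^{\rm vir}-\mathrm{ev}_{y_+}^*TM-\mathrm{ev}_{y_-}^*TM.$$

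At $t=0$ the points $x_j$ coincide, and $\gamma$ permutes the factors of $M^m$ cyclically. Restricting the Thom class to the diagonal gives
$$\mathrm{ch}_h(\alpha)=\prod_{j=1}^{m-1}(1-\gamma^j)^n\cdot\mathrm{ev}_{y_0}^*\mathrm{pt}=m^n\,\mathrm{ev}_{y_0}^*\mathrm{pt}.$$

Now apply formula (1), Lemma 1(3) and the Künneth decomposition of the two diagonals. The contribution of $\mathfrak D$ becomes a sum of products of three integrals. Each middle integral has the form in Proposition 6.

If $d_0>0$, then $\varepsilon>0$. Also $\varepsilon\le L$, by (3) and $E\le0$. So Proposition 6 shows that the contribution is zero.

If $d_0=0$, then $I_+$ and $I_-$ are singletons, and $\mathfrak B_0$ is a point. We have $Z_0=Z_0^\gamma=M$ and $T_0^{\rm vir}=TM$. Integrating over $M$ transfers the point constraint to both outer curves. The contribution is
$$m^n\,\chi_\gamma\big(Z_+(E_+),\mathrm{ev}^*[x]\big)\,\chi_\gamma\big(Z_-(E_-),\mathrm{ev}^*[x]\big),$$
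taken in the given weights.

Summing over weights and over $E_++E_-=E$, we find that $I(0,0)$ is $m^n$ times the coefficient of $q^E$ in $S_+(\gamma)S_-(\gamma)$. Comparison with (4), for every $E\le0$, proves Proposition 7. ∎

### 5.4. The contradiction

The series $S_\pm(1)$ have integer coefficients, and their product is $1+O(q^{>0})$. Their leading terms are therefore $\epsilon q^{a}$ and $\epsilon q^{-a}$, for some $a\in\mathbb R$ and $\epsilon\in\{1,-1\}$.

Every virtual character $\chi$ of $\mu_p$ satisfies
$$\chi(\zeta)\equiv\chi(1)\pmod{1-\zeta}$$
in $\mathbb Z[\zeta]$, and $\mathbb Z[\zeta]/(1-\zeta)=\mathbb F_p$. So the coefficient of $q^{a}$ in $S_+(\zeta)$ and the coefficient of $q^{-a}$ in $S_-(\zeta)$ are both nonzero.

The leading exponents of $S_+(\zeta)$ and $S_-(\zeta)$ are thus at most $a$ and $-a$. Their product is nonzero and has leading exponent at most $0$. This contradicts the second identity of Proposition 7.

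Hence $\mathrm{ur}(M)\le p\,\ell(H)$. Taking the infimum over $H$ proves the theorem. ∎

## References

- [AMS1] M. Abouzaid, M. McLean, I. Smith, *Complex cobordism, Hamiltonian loops and global Kuranishi charts*, arXiv:2110.14320.
- [AMS2] M. Abouzaid, M. McLean, I. Smith, *Gromov–Witten invariants in complex and Morava-local K-theories*, Geom. Funct. Anal. 34 (2024).
- [AS] M. Atallah, E. Shelukhin, *Hamiltonian no-torsion*, Geom. Topol. 27 (2023); arXiv:2008.11758.
- [BL] S. Bai, J. H. Lee, *Quantum Adams operations in quasimap K-theory*, preprint, 2025.
- [BS] Y. Bae, J. Schmitt, *Chow rings of stacks of prestable curves II*, J. Reine Angew. Math. (2023).
- [BSWX] S. Bai, E. Shelukhin, N. Wilkins, G. Xu, *Quantum Steenrod powers and Hamiltonian maps*, arXiv:2607.25960.
- [C] K. Costello, *Higher genus Gromov–Witten invariants as genus zero invariants of symmetric products*, Ann. of Math. 164 (2006).
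- [EG] D. Edidin, W. Graham, *Equivariant intersection theory*, Invent. Math. 131 (1998); *Riemann–Roch for equivariant Chow groups*, Duke Math. J. 102 (2000).
- [F] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.
- [FM] W. Fulton, R. MacPherson, *Categorical framework for the study of singular spaces*, Mem. Amer. Math. Soc. 243 (1981).
- [G] A. Givental, *On the WDVV equation in quantum K-theory*, Michigan Math. J. 48 (2000).
- [GT] A. Givental, V. Tonita, *The Hirzebruch–Riemann–Roch theorem in true genus-0 quantum K-theory*, MSRI Publ. 62 (2014).
- [H] A. Hirschi, *Properties of Gromov–Witten invariants defined via global Kuranishi charts*, Ann. H. Lebesgue 8 (2025).
- [HS] A. Hirschi, M. Swaminathan, *Global Kuranishi charts and a product formula in symplectic Gromov–Witten theory*, arXiv:2212.11797.
- [HLR] J. Hu, T.-J. Li, Y. Ruan, *Birational cobordism invariance of uniruled symplectic manifolds*, Invent. Math. 172 (2008).
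- [K] T. Kawasaki, *The index of elliptic operators over V-manifolds*, Nagoya Math. J. 84 (1981).
- [L] Y.-P. Lee, *Quantum K-theory I: Foundations*, Duke Math. J. 121 (2004).
- [M] D. McDuff, *Hamiltonian $S^1$-manifolds are uniruled*, Duke Math. J. 146 (2009).
- [MS] D. McDuff, D. Salamon, *Introduction to Symplectic Topology*, 3rd ed., Oxford, 2017.
- [MSS] C. Y. Mak, S. Seyfaddini, I. Smith, *Orbifold Hamiltonian Floer theory for global quotients*, arXiv preprint, February 2025.
- [P] L. Polterovich, *Growth of maps, distortion in groups and symplectic geometry*, Invent. Math. 150 (2002).
- [Se] P. Seidel, *$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings*, Geom. Funct. Anal. 7 (1997).
- [Sw] M. Swaminathan, *Rel-$C^\infty$ structures on Gromov–Witten moduli spaces*, J. Symplectic Geom. 19 (2021).
- [V] M. Vergne, *Equivariant index formulas for orbifolds*, Duke Math. J. 82 (1996).
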